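\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[The $C^{p'}$ conjecture beyond an absolute exponent]{Dimension-free regularity for $p$-Laplacian type equations and the $C^{p'}$ conjecture beyond an absolute exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
There is an absolute constant $p_0$ such that, for $p\ge p_0$ and in every dimension, $p$-harmonic functions are locally $C^{1,\alpha}$ with $\alpha=p^{-7/8}$. Hence the $C^{p'}$-regularity conjecture for the $p$-Poisson equation holds for all $p\ge p_0$ in all dimensions at once. More generally, if $p\ge p_0$, $1+\gamma>p^{7/8}$ and $f$ is bounded, then solutions of
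$$-|Du|^\gamma\big(\Delta u+(p-2)\Delta_\infty^Nu\big)=f$$
have the optimal regularity $C^{1,1/(1+\gamma)}$, and $|Du|^\gamma Du\in W^{1,q}_{\rm loc}$ for every finite $q$. The proof uses a coupling of three diffusions.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the optimal interior regularity for the equation
\begin{equation}\label{eq}
-|Du|^\gamma\big(\Delta u+(p-2)\Delta_\infty^Nu\big)=f\qquad\text{in }B_1\subset\R^n,
\end{equation}
where $n\ge2$, $\gamma>-1$, $f$ is bounded, and $\Delta_\infty^Nu=|Du|^{-2}D^2u\,Du\cdot Du$. The choice $\gamma=0$ gives the normalized $p$-Poisson equation, and $\gamma=p-2$ gives the usual one, $-\Delta_pu=f$. If $f=0$, the solutions are the $p$-harmonic functions for every $\gamma$.

Attouchi and Ruosteenoja \cite{AR}, after \cite{IS,APR}, proved that viscosity solutions of \eqref{eq} are $C^{1,\alpha}$ for some $\alpha(n,p,\gamma)>0$. For $\gamma>0$, the example $|x|^{(2+\gamma)/(1+\gamma)}$ shows that $\alpha\le 1/(1+\gamma)$. The \emph{$C^{p'}$ conjecture} asserts that this bound is attained when $\gamma=p-2>0$. In other words, functions with bounded $p$-Laplacian should be locally $C^{1,1/(p-1)}$. It suffices to show that $p$-harmonic functions satisfy a $C^{1,\alpha}$ estimate with some $\alpha>1/(p-1)$; see \cite{ATU2}.

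In the plane, the sharp exponent for $p$-harmonic functions was found by Iwaniec and Manfredi \cite{IM}, and the conjecture was proved by Ara\'ujo, Teixeira and Urbano \cite{ATU1}. For general solutions in higher dimensions the results are very recent. Lee and Lee \cite{LL} proved the conjecture for $2<p<2+\eps_n$, and Oh \cite{Oh1} found the sharp homogeneous exponent in a range of the same form. Ma, Wang and Zhu \cite{MWZ} proved the conjecture for $p\ge p_0(n)$. Their proof compares with the radial solution $|x|^{(p-n)/(p-1)}$ and needs, in particular, $p>n$. None of these results provides a value of $p$ for which the conjecture holds in all dimensions. We also mention the axially symmetric case \cite{Oh2} and the $C^{1,\alpha(n)}$ estimate for $p=\infty$ in \cite{OA}.

Our main theorem gives an exponent that is independent of the dimension and exceeds $1/(p-1)$ by a power of $p$.

\begin{theorem}\label{th1}
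There is an absolute constant $p_0$ with the following property. Let $p\ge p_0$, $n\ge2$ and $\alpha=p^{-7/8}$. Then every bounded $p$-harmonic function $u$ in $B_1\subset\R^n$ satisfies
$$\|Du\|_{C^{0,\alpha}(B_{1/2})}\le C(n,p)\,\|u\|_{L^\infty(B_1)}.$$
\end{theorem}

By a blow-up argument, it is enough to rule out non-affine entire solutions with globally $\alpha$-H\"older gradient. For such a solution we choose three points that almost maximize a scale invariant functional of their gradients. The essential factor of the functional is
$$Q(\xi_1,\xi_2)=|\xi_1||\xi_2|-\xi_1\cdot\xi_2=2\max_{|\nu|=1}(\xi_1\cdot\nu)_+(\xi_2\cdot\nu)_- .$$
Because it is a product, it keeps the points away from the critical set. From the three points we run coupled diffusions of the linearized equation, with a small extra drift. Extremality forces the gradients to stay almost constant along the paths. If the two gradients in $Q$ form a small angle, we can make the two corresponding paths meet, which is absurd. If the angle is not small, the third path shows that $u$ is very flat in a moving neighborhood. One of the other two paths keeps returning to this neighborhood with the wrong slope, which is again absurd. The dimension does not enter because the paths share all but a bounded number of their Brownian directions.

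Several ingredients have well-known ancestors. Couplings of diffusions go back to Lindvall and Rogers \cite{LR}. They are the probabilistic form of the Ishii--Lions method \cite{IL}, and were used for $p$-Laplacian type games in \cite{LP}. Evans and Smart \cite{ES} exploited the linearized equation and its adjoint for $p=\infty$. The flatness of a Lipschitz function near a segment of almost maximal slope is the mechanism behind \cite{CEG}, and a flatness estimate for large $p$ is also central in \cite{MWZ}. The product of a positive and a negative phase is modeled on the functional of Alt, Caffarelli and Friedman \cite{ACF}.

Theorem \ref{th1} has the following consequence for the inhomogeneous equation. We take $p_0$ so large that $p-1>p^{7/8}$ for $p\ge p_0$, and write
$$L=\|u\|_{L^\infty(B_1)}+\|f\|_{L^\infty(B_1)}^{1/(1+\gamma)}.$$

\begin{theorem}\label{th2}
Let $p\ge p_0$, $n\ge2$, $\gamma>-1$ and $f\in C(B_1)\cap L^\infty(B_1)$. Let $0<\mu<p^{-7/8}$ and $\mu\le1/(1+\gamma)$. Then every bounded viscosity solution of \eqref{eq} satisfies
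$$\|Du\|_{C^{0,\mu}(B_{1/2})}\le C(n,p,\gamma,\mu)\,L.$$
For $\gamma=p-2$ the same holds for bounded weak solutions of $-\Delta_pu=f\in L^\infty(B_1)$. In particular, the $C^{p'}$ conjecture is true for all $p\ge p_0$ and all $n$.
\end{theorem}

The last result is about second derivatives. For $\gamma>0$, the $W^{2,2}$ estimate of \cite{AR} requires $\gamma<1$, $\gamma$ close to $p-2$, and $f\in W^{1,1}$. For $\gamma=p-2$, Cianchi and Maz'ya \cite{CM} proved that $|Du|^{p-2}Du\in W^{1,2}_{\rm loc}$ when $f\in L^2$; see \cite{Kim} for recent weighted estimates. In the range where we obtain the optimal H\"older exponent, we reach every finite power of integrability.

\begin{theorem}\label{th3}
Let $p\ge p_0$ and $1+\gamma>p^{7/8}$, and let $u$ be a solution as in Theorem \ref{th2}. Then, for every $1<q<\infty$,
$$\big\||Du|^\gamma Du\big\|_{W^{1,q}(B_{1/2})}\le C(n,p,\gamma,q)\,L^{1+\gamma}.$$
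\end{theorem}

We do not prove the conjecture for $2<p<p_0$, and we do not compute $p_0$. The power $7/8$ comes from the method and is not expected to be sharp. The exponents and the threshold $p_0$ are independent of $n$, but the constants $C$ are not.

Section \ref{sec2} collects known facts. Section \ref{sec3} contains the proofs of Theorems \ref{th1} and \ref{th2}, and Section \ref{sec4} the proof of Theorem \ref{th3}. Two computations are left to the appendices.

\section{Preliminaries and notions of solution}\label{sec2}

Viscosity solutions of \eqref{eq} are understood as in \cite[Section 2]{AR}. We use the following known facts.

\begin{enumerate}
\item[(F1)] There is $\alpha_0=\alpha_0(n,p,\gamma)>0$ such that viscosity solutions satisfy $\|Du\|_{C^{0,\alpha_0}(B_r)}\le C(n,p,\gamma,r)L$ for $r<1$. This is \cite[Theorem 1.1]{AR} together with homogeneity.
\item[(F2)] Let $\gamma\ge0$. A locally uniform limit of solutions whose right-hand sides tend uniformly to zero is $p$-harmonic. This follows from stability, \cite[Lemma 2.6]{AR}, and the equivalence of weak and viscosity solutions \cite{JLM}.
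\item[(F3)] Let $a(x)$ be uniformly elliptic and H\"older continuous, and let $g$ be bounded and continuous. Viscosity solutions of $\tr(a(x)D^2u)=g$ satisfy interior $W^{2,q}$ estimates for all $q<\infty$ \cite[Theorem 7.1]{CC}.
\item[(F4)] A $p$-harmonic function is smooth where $Du\ne0$. If $\rho/2\le|Du|\le2\rho$ in $B_{2R}$, then $|D^{j+1}u|\le C(n,p,j)\rho R^{-j}$ in $B_R$. This follows from (F1) and Schauder theory.
\end{enumerate}

Let $u$ be $p$-harmonic and put $m=p-2>0$. On $\{Du\ne0\}$ we write
\begin{gather*}
\xi=Du,\qquad \rho=|Du|,\qquad e=\xi/\rho,\qquad S=D^2u,\\
A=I+m\,e\otimes e,\qquad \kappa=\rho^{-1}(I-e\otimes e)Se .
\end{gather*}
The equation reads $\tr(AS)=0$. Differentiating it, and using $\kappa\cdot e=0$, we find that
\begin{equation}\label{lin}
\mathcal Lu=0,\qquad \mathcal L(\partial_ku)=0,\qquad\text{where }\ \mathcal L=\tr(AD^2\,\cdot\,)+2m\,\kappa\cdot D .
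\end{equation}
Matrices are measured in the Hilbert--Schmidt norm unless we say otherwise.

We shall consider random variables $X$ indexed by a sequence $p\to\infty$. For positive numbers $a=a(p)$, we write $X=O_P(a)$ if the family $|X|/a$ is tight, and $X=o_P(a)$ if $|X|/a\to0$ in probability. The quadratic variation of a vector process is the sum of those of its components. The following fact will be used without comment. If a continuous local martingale starts at $0$ and has total quadratic variation $O_P(a^2)$, then the supremum of its norm is $O_P(a)$, and likewise for $o_P$. To see this, stop when the quadratic variation reaches a multiple of $a^2$ and apply Doob's inequality. No constant here depends on the dimension.

\section{H\"older regularity of the gradient}\label{sec3}

The core of the paper is the following Liouville theorem.

\begin{proposition}\label{liouville}
There is an absolute constant $p_0$ such that the following holds for $p\ge p_0$, $\alpha=p^{-7/8}$ and every $n\ge2$. If $u$ is $p$-harmonic in $\R^n$ and $[Du]_{C^{0,\alpha}(\R^n)}<\infty$, then $u$ is affine.
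\end{proposition}

The proof occupies Sections \ref{s31}--\ref{s34}. Suppose that the proposition is false. Then there is a sequence $p\to\infty$ with non-affine solutions $u$, in arbitrary dimensions $n=n(p)$. All limits are taken along this sequence, and $p$ is assumed to be large. Unless their dependence is indicated, the constants in these four subsections are absolute. We put
\begin{equation}\label{epsdef}
\eps=p^{-0.87},\qquad\text{so that}\qquad \alpha\log p=o(\eps).
\end{equation}

\subsection{An extremal triple}\label{s31}

For $\xi_0,\xi_1,\xi_2\in\R^n$ write $\rho_i=|\xi_i|$ and $e_i=\xi_i/\rho_i$, and define
\begin{gather*}
Q=\rho_1\rho_2-\xi_1\cdot\xi_2=\tfrac12\rho_1\rho_2|e_1-e_2|^2,\qquad
N=\rho_0^2+\tfrac1{100}(\rho_1^2+\rho_2^2),\\
\Psi(\xi_0,\xi_1,\xi_2)=\log(QN)\in[-\infty,\infty).
\end{gather*}

\begin{lemma}\label{triple}
After translating and dilating the variable, and applying an increasing affine map to $u$, we have $u(0)=0$, the vector $\omega=Du(0)$ has length one, and there is a triple $x_0=0$, $x_1$, $x_2$ of diameter one with the following properties. First, $Q(Du(x_1),Du(x_2))>0$. Second, the function
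$$\Phi(y_0,y_1,y_2)=\Psi(Du(y_0),Du(y_1),Du(y_2))-\Psi(Du(x_0),Du(x_1),Du(x_2))$$
satisfies
\begin{equation}\label{max}
\Phi(y_0,y_1,y_2)\le\alpha+4\alpha\log\diam\{y_0,y_1,y_2\}\qquad\text{for all triples}.
\end{equation}
Third,
\begin{equation}\label{sizes}
1/8\le\max\{|Du(x_1)|,|Du(x_2)|\}\le3/2 .
\end{equation}
\end{lemma}

\begin{proof}
Assume first that $[Du]_{C^{0,\alpha}}\le1$. Consider a triple of diameter $d>0$, and let $\rho$ be the largest of the three values of $|Du|$. If $\rho\le4d^\alpha$, then $QN\le Cd^{4\alpha}$. Otherwise $R=(\rho/4)^{1/\alpha}>d$, and (F4) applies in the ball of radius $2R$ around the point where $\rho$ is attained. Since $Q\le|\xi_1-\xi_2|^2$ and $4\alpha\le2$, we get
$$QN\le C(n,p)\rho^4(d/R)^2\le C(n,p)\,d^{4\alpha}.$$
Thus $\sup QN/d^{4\alpha}$ is finite. It is also positive. Otherwise all nonzero gradients would have the same direction, so $u$ would depend on one variable and be affine. Choose a triple at which $QN/d^{4\alpha}$ is at least $e^{-\alpha}$ times its supremum. This property is invariant under the listed transformations, and it gives \eqref{max}.

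Now let $\xi_i=Du(x_i)$. If $\rho_1\ge\rho_2$, then \eqref{max} for $(x_1,x_1,x_2)$ gives $\rho_1^2\le e^\alpha+(e^\alpha-1)\rho_1^2/50$, so $\rho_1\le3/2$. The other case is symmetric. Next choose $i\in\{1,2\}$ with $|e_i-\omega|\ge|e_1-e_2|/2$. Applying \eqref{max} to $(x_0,x_0,x_i)$ gives $Q(\omega,\xi_i)\le2Q(\xi_1,\xi_2)$. Hence $\rho_i/8\le\rho_1\rho_2$, which is the lower bound in \eqref{sizes}.
\end{proof}

We denote by $\vartheta\in(0,2]$ the value of $|e_1-e_2|$ at this triple.

The function $\Psi$ is not convex. However, it is uniformly convex modulo its three partial gradients. To state this, write a variation of $\xi_i$ as $\dot\xi_i=\rho_i(\ell_ie_i+f_i)$ with $f_i\perp e_i$. Thus $f_i$ is the corresponding variation of $e_i$.

\begin{lemma}\label{algebra}
Suppose that $Q>0$ and $\rho_0/10\le\max\{\rho_1,\rho_2\}\le2\rho_0$. Then, for every variation $\dot\xi=(\dot\xi_0,\dot\xi_1,\dot\xi_2)$,
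$$D^2\Psi(\dot\xi,\dot\xi)+4\sum_{i=0}^2(\Psi_{\xi_i}\cdot\dot\xi_i)^2\ge c\Big(\sum_{i=0}^2\frac{|\dot\xi_i|^2}{\rho_i^2}+\frac{|f_1-f_2|^2}{|e_1-e_2|^2}\Big),$$
where $c>0$ is absolute.
\end{lemma}

The proof is given in Appendix \ref{appA}.

\subsection{Three coupled diffusions}\label{s32}

Let $(Z,W)$ be a Brownian motion in $\R^n\times\R$, and let $W'$ be an independent scalar Brownian motion. Given a progressively measurable control $v_t\in\R^{n+1}$ with $|v_t|\le1/2$, put $R=(I-v\otimes v)^{1/2}$ and
\begin{equation}\label{noise}
\begin{aligned}
d(Z^0,W^0)=d(Z^1,W^1)&=R\,d(Z,W)+v\,dW',\\
d(Z^2,W^2)&=R\,d(Z,W)-v\,dW'.
\end{aligned}
\end{equation}
By L\'evy's theorem, each $(Z^i,W^i)$ is a Brownian motion. We shall take $v=0$ in Section \ref{s34}. In Section \ref{s33}, $v$ will be a smooth function of the three positions and of two auxiliary variables.

For $i=0,1,2$ we solve
\begin{equation}\label{sde}
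dX^i=dZ^i+\sqrt m\,e_i\,dW^i+(m\kappa_i+b_i)\,dt,\qquad X^i_0=x_i .
\end{equation}
Here and below, the subscript $i$ on $\xi,\rho,e,S,A,\kappa$ means evaluation at $X^i_t$. The extra drift is
$$b_i=\Lambda_iA_ig_i,\qquad g_i=S_i\Psi_{\xi_i},\qquad \Lambda_0=1/\eps,\quad\Lambda_1=\Lambda_2=3 .$$
The coefficients are smooth on the open set where $\rho_0>0$ and $Q>0$, so the solution exists until it leaves all compact subsets of this set. By \eqref{lin} and It\^o's formula,
\begin{equation}\label{ito}
\begin{aligned}
d\xi_i&=S_i\big(dZ^i+\sqrt m\,e_i\,dW^i+b_i\,dt\big),\\
du(X^i)&=\xi_i\cdot\big(dZ^i+\sqrt m\,e_i\,dW^i+b_i\,dt\big).
\end{aligned}
\end{equation}
Put $\delta=e_1-e_2$ and $\Phi_t=\Phi(X^0_t,X^1_t,X^2_t)$. We define the energy by
$$E=\sum_{i=0}^2\frac{\tr(S_iA_iS_i)}{\rho_i^2}+\frac1{|\delta|^2}\frac{d\langle\delta\rangle}{dt}+\sum_{i=0}^2\Lambda_i\,g_i\cdot A_ig_i,\qquad \cE_t=\int_0^tE .$$
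Note that $d\langle\xi_i\rangle=\tr(S_iA_iS_i)\,dt$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{drifts}
m|\kappa_i|^2\le E,\qquad |b_i|^2\le p\Lambda_iE,\qquad |S_ib_i|\le\sqrt{\Lambda_i}\,\rho_iE .
\end{equation}

Fix $T\ge1$, independent of $p$. Let $\tau$ be the minimum of $T$ and the first time at which one of the following inequalities fails:
\begin{equation}\label{good}
\begin{gathered}
\cE_t<\eps,\qquad \Phi_t>-\eps,\qquad |\log\rho_0|<\eps,\qquad \diam\{X^0_t,X^1_t,X^2_t\}<p,\\
|\xi_i-\xi_i(0)|<\sqrt\eps\,\rho_i(0)\quad(i=1,2),\qquad |\delta-\delta(0)|<\sqrt\eps\,\vartheta+\eps .
\end{gathered}
\end{equation}
While \eqref{good} holds, $\rho_0$ and $Q$ are bounded away from zero, and by \eqref{drifts},
\begin{equation}\label{driftint}
\int_0^t|m\kappa_i+b_i|\le C\sqrt{pT\Lambda_i\eps}.
\end{equation}
So the paths remain bounded, and the solution exists on $[0,\tau]$.

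\begin{lemma}\label{persist}
For every fixed $T$ we have $\PP(\tau=T)\to1$.
\end{lemma}

\begin{proof}
By \eqref{sizes} and \eqref{good}, Lemma \ref{algebra} applies on $[0,\tau]$. Each scalar component of $(Z,W,W')$ has a coefficient $\dot\xi$ in the equation for $(\xi_0,\xi_1,\xi_2)$. We apply the lemma to each of these coefficients and sum. The squares $(\Psi_{\xi_i}\cdot\dot\xi_i)^2$ add up to $g_i\cdot A_ig_i$, while the drift $b_i$ contributes $\Lambda_i\,g_i\cdot A_ig_i$ to the drift of $\Phi_t$. Since $\Lambda_i-2\ge\Lambda_i/3$, the drift of $\Phi_t$ is at least $cE$.

On $[0,\tau]$ we have $-\eps\le\Phi_t\le5\alpha\log p$ by \eqref{max}. As $\Phi_0=0$, it follows that
$$0\le c\,\EE\,\cE_\tau\le\EE\,\Phi_\tau\le5\alpha\log p=o(\eps).$$
Thus $\cE_\tau=o_P(\eps)$. Since $\EE\,\Phi_\tau\ge0$, we also get
$$\PP(\Phi_\tau=-\eps)\le5\eps^{-1}\alpha\log p\to0 .$$

We check the other conditions in \eqref{good}, uniformly on $[0,\tau]$. For $i=1,2$, the drift and the rate of quadratic variation of $\xi_i/\rho_i(0)$ are at most $CE$, by \eqref{ito} and \eqref{drifts}. Hence $\xi_i-\xi_i(0)=o_P(\sqrt\eps\,\rho_i(0))$.

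By It\^o's formula, the drifts of $e_1$ and $e_2$ are also at most $CE$. Moreover, $\langle\delta\rangle_\tau\le(2\vartheta+\eps)^2\cE_\tau$. Hence $\delta-\delta(0)=o_P(\sqrt\eps\,\vartheta+\eps)$.

Next, $g_0=(2\rho_0^2/N)\,D\log\rho(X^0)$, and $1\le2\rho_0^2/N\le2$. So $\log\rho_0$ has rate of quadratic variation at most $g_0\cdot A_0g_0\le\eps E$. Its drift consists of an It\^o correction, which is at most $E$, and of the term $b_0\cdot D\log\rho$, which is at most $\Lambda_0\,g_0\cdot A_0g_0\le E$ in absolute value. Hence $\log\rho_0=o_P(\eps)$.

Finally, $Z^i-Z^j$ has quadratic variation at most $T$, whatever the dimension. By \eqref{sde} and \eqref{driftint},
\begin{equation}\label{near}
\sup_{t\le\tau}|X^i_t-Z^i_t|=O_P(\sqrt p).
\end{equation}
So the diameter of the triple is $O_P(\sqrt p)$. Therefore each condition in \eqref{good} fails at time $\tau$ with probability tending to zero.
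\end{proof}

After passing to a subsequence, either $\vartheta\le p^{-0.07}$ for all $p$, or $\vartheta>p^{-0.07}$ for all $p$. We derive a contradiction in each case.

\subsection{The case of a small angle}\label{s33}

Assume that $\vartheta\le p^{-0.07}$. We choose the control so as to bring $X^1$ and $X^2$ together. Their difference has an unavoidable noise in the direction of $\delta$, and the next lemma is designed to handle it. Its proof is in Appendix \ref{appB}.

\begin{lemma}\label{lyap}
On the set of $Y=(y,w)\in(\R^{n+1}\times\R)\setminus\{0\}$ there are a smooth function $F$ and a smooth map $k$ with values in the closed unit ball of $\R^{n+1}$ such that
\begin{gather*}
c|Y|^{1/2}\le F\le C|Y|^{1/2},\qquad |DF|\le C|Y|^{-1/2},\qquad \|D^2F\|_{\rm op}\le C|Y|^{-3/2},\\
D_y^2F(k,k)+\partial_w^2F\le-c|Y|^{-3/2}.
\end{gather*}
The constants $c,C>0$ are absolute.
\end{lemma}

Write $k=(k',k'')\in\R^n\times\R$, and put
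$$\eta=p^{-1/4},\qquad \bar e=\tfrac12(e_1(0)+e_2(0)),\qquad\bar\delta=\delta(0).$$
For $i=1,2$ we split the extra drift as
$$b_i=3g_i+\sqrt m\,h_ie_i,\qquad h_i=3\sqrt m\,e_i\cdot g_i,\qquad |g_i|^2+h_i^2\le CE.$$
Let $d\overline W$ be the last component of $R\,d(Z,W)$. We adjoin to \eqref{sde} two scalar processes starting at zero,
\begin{equation}\label{aux}
ds=k''\,dW'+\eta^{-1}(h_1-h_2)\,dt,\qquad dw=d\overline W+\tfrac12(h_1+h_2)\,dt,
\end{equation}
and define $\zeta\in\R^n$ by
\begin{equation}\label{coords}
X^1-X^2=\zeta+\eta\sqrt m\,s\,\bar e+\sqrt m\,w\,\bar\delta .
\end{equation}
We close the system by setting
$$y=(\zeta,s),\qquad Y=(y,w),\qquad k=k(Y),\qquad v=\tfrac12(k',\eta k'').$$
If $Y=0$, then $X^1=X^2$ and so $Q=0$. Hence the enlarged system has smooth coefficients wherever $\rho_0>0$ and $Q>0$. The processes $s$ and $w$ remain bounded while \eqref{good} holds. So Section \ref{s32} applies, and $Y\ne0$ on $[0,\tau]$. Also $|Y_0|=|x_1-x_2|\le1$.

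By \eqref{noise} we have $dZ^1-dZ^2=k'\,dW'$ and $dW^{1,2}=d\overline W\pm\frac12\eta k''\,dW'$. Since $e_{1,2}(0)=\bar e\pm\bar\delta/2$, equations \eqref{sde}, \eqref{aux} and \eqref{coords} give
\begin{align*}
d\zeta={}&k'\,dW'+\sqrt m\,(\delta-\bar\delta)\,d\overline W+\eta\sqrt m\,k''\Big(\frac{e_1+e_2}2-\bar e\Big)dW'\\
&+\big[m(\kappa_1-\kappa_2)+3(g_1-g_2)\big]dt\\
&+\sqrt m\,\big[h_1(e_1-e_1(0))-h_2(e_2-e_2(0))\big]dt .
\end{align*}
To estimate $\kappa_1-\kappa_2$, write the martingale part of $de_i$ as $G_i\,d(Z^i,W^i)$. The last column of $G_i$ is $\sqrt m\,\kappa_i$. Since $R^2\ge\frac34I$,
$$\tfrac34\,m|\kappa_1-\kappa_2|^2\le|(G_1-G_2)R|^2\le\frac{d\langle\delta\rangle}{dt}\le(2\vartheta+\eps)^2E .$$
The last row of $R$ differs from the last coordinate vector by at most $\eta$. Also, $|e_i-e_i(0)|\le2\sqrt\eps$ for $i=1,2$. Therefore, on $[0,\tau]$,
$$dY=(k\,dW',\,dW)+\Sigma\,d(Z,W,W')+r\,dt,$$
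where, by \eqref{good},
\begin{align*}
|\Sigma|&\le C\big(\sqrt{p\eps}\,\vartheta+\sqrt p\,\eps+\eta\sqrt{p\eps}+\eta\big)\le Cp^{-0.005},\\
\int_0^\tau|r|^2&\le C\eps\big(p(\vartheta+\eps)^2+1+p\eps+\eta^{-2}\big)\le Cp^{-0.01}.
\end{align*}

The main noise term $(k\,dW',dW)$ has Hilbert--Schmidt norm at most $\sqrt2$. So $\Sigma$ changes the It\^o correction of $F(Y)$ by at most $C|\Sigma||Y|^{-3/2}$. By Lemma \ref{lyap} and Young's inequality, the drift of $F(Y)$ is at most
$$-c|Y|^{-3/2}+C|r|^2F(Y)$$
for large $p$. With the same constant $C$, put $\Gamma_t=\exp(-C\int_0^t|r|^2)\in[\frac12,1]$. Then
$$\Gamma_tF(Y_t)+c\int_0^t\Gamma\,|Y|^{-3/2},$$
stopped at $\tau$, is a nonnegative supermartingale. It follows that
$$\EE\int_0^\tau|Y|^{-3/2}\le C,\qquad \EE\int_0^\tau|Y|^{1/2}\le CT .$$
H\"older's inequality now gives
$$T\,\PP(\tau=T)\le\EE\,\tau\le\Big(\EE\int_0^\tau|Y|^{-3/2}\Big)^{1/4}\Big(\EE\int_0^\tau|Y|^{1/2}\Big)^{3/4}\le CT^{3/4},$$
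where $C$ is absolute. For a large fixed $T$, this contradicts Lemma \ref{persist}.

\subsection{The case of a large angle}\label{s34}

Assume that $\vartheta>p^{-0.07}$, and take $v=0$. Then all three paths are driven by $(Z,W)$, and $W'$ is free for another use. Let
$$\phi(x)=u(x)-\omega\cdot x .$$
We first show that $\phi$ is very small near the Brownian path $Z$.

\begin{lemma}\label{flat}
Fix $T$. Let $t_*\in(0,T]$ be a random time determined by $W$, with $1/t_*=O_P(1)$. Let $x_*$ be a random point with $x_*-Z_{t_*}=O_P(\sqrt{p\eps})$. Then $\phi(x_*)=O_P(\eps\sqrt p)$.
\end{lemma}

\begin{proof}
\textbf{Step 1}: A gradient bound. Let $t\le\tau$ and $|x-X^0_t|\le p$. By \eqref{max}, \eqref{epsdef} and \eqref{good},
$$\Phi(x,X^1_t,X^2_t)\le\eps\le\Phi_t+2\eps .$$
The two triples have the same $Q$, so
$$|Du(x)|^2\le\rho_0^2+(e^{2\eps}-1)N(\xi_0,\xi_1,\xi_2)\le1+C\eps .$$
By Lemma \ref{persist} and \eqref{near}, there is an absolute $C_1$ such that, with probability tending to one,
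\begin{equation}\label{lip}
|Du|<1+C_1\eps\quad\text{in }B_{p/2}(Z_t),\qquad\text{for all }t\le T .
\end{equation}

\textbf{Step 2}: Two auxiliary paths. Let $X^\pm$ start at $0$ and solve
$$dX^\pm=dZ\pm\sqrt m\,e(X^\pm)\,dW'+m\kappa(X^\pm)\,dt .$$
In this step $\xi,\rho,e,\kappa$ are evaluated at $X^\pm$. Fix $H\ge1$. Let $\tau^\pm$ be the first time at which $t=T$, or $\rho=1+C_1\eps$, or $\xi\cdot\omega=1-H\eps$. On $[0,\tau^\pm]$, the process $\xi$ is a bounded martingale starting at $\omega$, by \eqref{lin}. There we have
$$|\xi-\omega|^2+|e-\omega|^2+|\rho-\omega\cdot e|\le C_H\eps .$$
In particular $\EE\langle\xi\rangle_{\tau^\pm}\le C_H\eps$, so $\int_0^{\tau^\pm}m|\kappa|=O_P(\sqrt{p\eps})$. These bounds also show that the paths exist up to $\tau^\pm$. Uniformly on $[0,\tau^\pm]$ we get
\begin{equation}\label{xpm}
X^\pm_t-Z_t=\pm\sqrt m\,W'_t\,\omega+O_P(\sqrt{p\eps}).
\end{equation}
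Since $\kappa\cdot e=0$, we also have
$$d\phi(X^\pm)=(\xi-\omega)\cdot dZ\pm\sqrt m\,(\rho-\omega\cdot e)\,dW'+m\,(e-\omega)\cdot\kappa\,dt .$$
As $p\eps\ge1$, this yields
\begin{equation}\label{phipm}
\sup_{t\le\tau^\pm}|\phi(X^\pm_t)|=O_P(\eps\sqrt p).
\end{equation}
By \eqref{lip} and \eqref{xpm}, the probability of stopping at $\rho=1+C_1\eps$ tends to zero. The nonnegative martingale $1+C_1\eps-\xi\cdot\omega$ shows that the probability of stopping at $\xi\cdot\omega=1-H\eps$ is at most $C_1/H$. Since $H$ is arbitrary, it is enough to prove the lemma on the event where \eqref{lip} holds and $\tau^+=\tau^-=T$.

\textbf{Step 3}: Flatness. Put $d^\pm=X^\pm_{t_*}-x_*$. Since $W'$ is independent of $t_*$, both $|W'_{t_*}|$ and its reciprocal are $O_P(1)$. By \eqref{xpm}, with probability tending to one the numbers $\omega\cdot d^\pm$ have opposite signs and are comparable in size to $\sqrt p\,|W'_{t_*}|$. The components of $d^\pm$ orthogonal to $\omega$ are $O_P(\sqrt{p\eps})$. Hence
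$$(1+C_1\eps)|d^\pm|=|\omega\cdot d^\pm|+O_P(\eps\sqrt p).$$
With probability tending to one, the three points $x_*$, $X^\pm_{t_*}$ lie in $B_{p/2}(Z_{t_*})$. Then \eqref{lip} gives
$$\big|\phi(X^\pm_{t_*})-\phi(x_*)+\omega\cdot d^\pm\big|=|u(X^\pm_{t_*})-u(x_*)|\le|\omega\cdot d^\pm|+O_P(\eps\sqrt p).$$
In view of \eqref{phipm}, one choice of sign bounds $\phi(x_*)$ from below and the other bounds it from above.
\end{proof}

We now follow one of the paths $X^1$, $X^2$ between two nearby zeros of $W$. Let $J=\lceil p^{0.28}\rceil$ and $\sigma=1/J$. Put $t_0=0$. Given $t_j$, wait until $|W|=\sigma$, and let $t_{j+1}$ be the next zero of $W$. By scaling, the law of $(t_{j+1}-t_j)/\sigma^2$ is a fixed distribution on $(0,\infty)$.

The time $t_j$ consists of $j$ waiting times, of total mean $j\sigma^2$, and $j$ return times. The sum of the return times is distributed as the hitting time of the level $j\sigma$. Hence $t_{2J}=O_P(1)$ and $1/t_J=O_P(1)$. By Lemma \ref{persist}, we can fix $T$ so that the event
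$$G=\{t_{2J}\le T=\tau\}$$
has probability at least $1/2$ for large $p$. Since $\cE_\tau\le\eps$, there is a deterministic index $j\in[J,2J)$ such that the stopping times $t'=t_j\wedge\tau$ and $t''=t_{j+1}\wedge\tau$ satisfy
\begin{equation}\label{window}
\EE(\cE_{t''}-\cE_{t'})\le\eps\sigma,\qquad t''-t'=O_P(\sigma^2).
\end{equation}

Choose $i\in\{1,2\}$ with $|e_i(0)-\omega|\ge\vartheta/2$. Then $\nu=\xi_i(0)-\omega$ satisfies $|\nu|\ge\vartheta/4$. By \eqref{sde}, \eqref{good} and \eqref{driftint},
$$X^i_t-Z_t=\sqrt m\,W_t\,e_i(0)+O_P(\sqrt{p\eps})$$
uniformly on $[0,\tau]$. On $G$ we have $W_{t'}=W_{t''}=0$. We apply Lemma \ref{flat} with $t_*=t_j\wedge T$ and with $t_*=t_{j+1}\wedge T$, taking $x_*=X^i_{t_*}$ on $G$ and $x_*=Z_{t_*}$ off $G$. This gives
\begin{equation}\label{small}
\big(\phi(X^i_{t''})-\phi(X^i_{t'})\big)\mathbf 1_G=O_P(\eps\sqrt p)=O_P(p^{-0.37}).
\end{equation}

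We compute the same increment from \eqref{sde} and \eqref{ito}. With $M=\rho_i-\omega\cdot e_i$,
$$d\phi(X^i)=(\xi_i-\omega)\cdot dZ+\sqrt m\,M\,dW+\big[(\xi_i-\omega)\cdot b_i-m\,\omega\cdot\kappa_i\big]dt .$$
We integrate over $[t',t'']$ and use \eqref{window} on each of the three terms.

Since $|\xi_i-\xi_i(0)|\le2\sqrt\eps$, the first term gives $\nu\cdot(Z_{t''}-Z_{t'})+O_P(\sqrt\eps\,\sigma)$.

The drift and the rate of quadratic variation of $M$ are at most $CE$. So $M-M_{t'}=O_P(\sqrt{\eps\sigma})$ uniformly on $[t',t'']$, and the second term gives
$$\sqrt m\,M_{t'}(W_{t''}-W_{t'})+O_P(\sqrt{p\eps\sigma}\,\sigma).$$
The leading part vanishes on $G$.

By \eqref{drifts}, the bracket is at most $C\sqrt{pE}$ in absolute value. So the third term gives $O_P(\sqrt{p\eps\sigma}\,\sigma)$, by the Cauchy--Schwarz inequality.

Since $\sqrt\eps\,\sigma\le\sqrt{p\eps\sigma}\,\sigma\le p^{-0.355}$, comparison with \eqref{small} shows that
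\begin{equation}\label{contra}
\nu\cdot(Z_{t_{j+1}}-Z_{t_j})\,\mathbf 1_G=O_P(p^{-0.355}).
\end{equation}
But $Z$ is independent of the times $t_j$. Hence $\nu\cdot(Z_{t_{j+1}}-Z_{t_j})/(|\nu|\sigma)$ has a fixed law with no atom at zero. Moreover $|\nu|\sigma\ge p^{-0.35}/8$ and $\PP(G)\ge1/2$. This contradicts \eqref{contra}, and Proposition \ref{liouville} is proved. \qed

\subsection{Proof of Theorem \ref{th1}}

From now on $p\ge p_0$ is fixed, and constants may depend on $n$ and $p$. We use a blow-up argument in the style of Simon \cite{Si}. Let $d(x)=1-|x|$ and
$$[Du]^*=\sup_{x\ne y\in B_1}\min\{d(x),d(y)\}^\alpha\,\frac{|Du(x)-Du(y)|}{|x-y|^\alpha}.$$
We claim that, in every dimension, $p$-harmonic functions $u\in C^2(\overline B_1)$ satisfy
\begin{equation}\label{apriori}
[Du]^*\le C\|Du\|_{L^\infty(B_1)}.
\end{equation}

Otherwise there are such functions $u_j$ with $[Du_j]^*=1$ and $\|Du_j\|_{L^\infty}\to0$. Choose $x_j,y_j$ at which the weighted quotient is at least $1/2$, with $d_j=d(x_j)\le d(y_j)$. Put $r_j=|x_j-y_j|$. Then $r_j/d_j\to0$. The functions
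$$v_j(x)=d_j^\alpha r_j^{-1-\alpha}\big(u_j(x_j+r_jx)-u_j(x_j)\big)$$
are $p$-harmonic and satisfy $[Dv_j]_{C^{0,\alpha}}\le2$ in $B_{d_j/(2r_j)}$. In addition, $|Dv_j(z_j)-Dv_j(0)|\ge1/2$ for some unit vectors $z_j$. Along a subsequence, $v_j-Dv_j(0)\cdot x$ converges in $C^1_{\rm loc}(\R^n)$ to a non-affine function $v$ with $[Dv]_{C^{0,\alpha}(\R^n)}\le2$.

If a subsequence of $Dv_j(0)$ converges to some $\xi$, then $v+\xi\cdot x$ contradicts Proposition \ref{liouville}. If not, then along a subsequence $Dv_j/|Dv_j|$ converges locally uniformly to a constant unit vector $e$. By stability of viscosity solutions, $\tr((I+m\,e\otimes e)D^2v)=0$. Since $Dv$ grows sublinearly, $v$ is affine, which is again a contradiction. This proves \eqref{apriori}.

Now let $u$ be any bounded $p$-harmonic function in $B_1$, with $|u|\le1$. For $0<\eta<1$, let $u_\eta$ minimize $\int_{B_{7/8}}(\eta^2+|Dv|^2)^{p/2}$ among functions with the boundary values of $u$. It is classical that $u_\eta$ is smooth in $B_{7/8}$, that $|u_\eta|\le1$, and that $u_\eta\to u$ in $W^{1,p}$ as $\eta\to0$; see \cite{Le}. The function $u_\eta(x)+\eta x_{n+1}$ is smooth and $p$-harmonic in $n+1$ variables. By (F1) and \eqref{apriori} in dimension $n+1$, applied in small balls, $Du_\eta$ is bounded in $C^{0,\alpha}(B_{1/2})$ independently of $\eta$. Letting $\eta\to0$ proves the theorem. \qed

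\subsection{Proof of Theorem \ref{th2}}\label{s36}

The passage to the inhomogeneous equation follows the scheme of \cite{ATU1,ATU2}. If $\gamma<0$, then by \cite[Lemma 2.5]{AR} the function $u$ solves \eqref{eq} with $\gamma=0$ and right-hand side $f|Du|^{-\gamma}$. By (F1), this right-hand side is continuous and locally bounded by $CL$. We may therefore assume that $\gamma\ge0$.

\begin{lemma}\label{osc}
There are $\lambda\in(0,1/4)$ and $\eps_0\in(0,1)$, depending on $n,p,\gamma,\mu$, with the following property. If $u$ solves \eqref{eq} with $|Du|\le1$ and $|f|\le\eps_0$ in $B_1$, then $|Du-Du(0)|\le\lambda^\mu/4$ in $B_\lambda$.
\end{lemma}

\begin{proof}
Since $\mu<\alpha$, Theorem \ref{th1} allows us to fix $\lambda$ so that the conclusion holds with $\lambda^\mu/8$ when $f=0$. Suppose that no $\eps_0$ works. Then there are counterexamples with $u_j(0)=0$ and $f_j\to0$ uniformly. By (F1) and (F2), a subsequence converges in $C^1_{\rm loc}(B_1)$ to a $p$-harmonic function. This contradicts the choice of $\lambda$.
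\end{proof}

Fix a point of $B_{1/2}$. We rescale the ball of radius $1/4$ around it to $B_1$ and divide $u$ by $CL$. By (F1), we may then assume that $|Du|\le1$ and $|f|\le\eps_0$ in $B_1$. It remains to show that $|Du(x)-Du(0)|\le C|x|^\mu$.

The functions $u_j(x)=\lambda^{-j(1+\mu)}u(\lambda^jx)$ solve \eqref{eq} with right-hand sides $\lambda^{j(1-(1+\gamma)\mu)}f(\lambda^jx)$, which are bounded by $\eps_0$. Let $k\in\{0,1,\dots,\infty\}$ be the first index with $|Du_k(0)|>\lambda^\mu/2$. It is finite exactly when $Du(0)\ne0$. Lemma \ref{osc} and induction give $|Du_j|\le1$ in $B_1$ for all finite $j\le k$. This proves the desired inequality for $|x|\ge\lambda^{k+1}/2$, and for all $x$ if $k=\infty$.

If $k$ is finite, then Lemma \ref{osc} gives $\lambda^\mu/4\le|Du_k|\le1$ in $B_\lambda$. There $u_k$ solves a linear uniformly elliptic equation with a bounded continuous right-hand side. Its coefficients are uniformly H\"older continuous by (F1). So (F3) gives
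\begin{equation}\label{w2q}
\|D^2u_k\|_{L^q(B_{\lambda/2})}\le C_q\qquad\text{for all }q<\infty .
\end{equation}
Morrey's inequality now proves the desired inequality for $|x|<\lambda^{k+1}/2$.

Finally, let $u$ be a bounded weak solution of $-\Delta_pu=f\in L^\infty$. Mollify $f$ and solve the corresponding Dirichlet problems in $B_{7/8}$ with the boundary values of $u$. The solutions are viscosity solutions, are bounded by $CL$ by comparison, and converge to $u$ in $W^{1,p}$. The estimate therefore passes to the limit. \qed

\section{$W^{1,q}$ regularity}\label{sec4}

\noindent\emph{Proof of Theorem \ref{th3}.}
By the approximation just described, it suffices to treat viscosity solutions. We may assume that $L=1$. Put $V=|Du|^\gamma Du$ and $U=\{x\in B_{1/2}:V(x)\ne0\}$.

At a point $x\in U$ we run the iteration of Section \ref{s36} with $\mu=1/(1+\gamma)$. It stops at a finite index $k$. For this $\mu$ and the normalized solution, we have
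$$|Du_k|^\gamma Du_k=\lambda^{-k}V(\lambda^k\,\cdot\,),$$
so the rescaling preserves averages of $|DV|^q$. Since $|Du_k|$ is bounded above and below in $B_\lambda$, the estimate \eqref{w2q} provides a radius $r_x\le1/4$ such that, in the original variables,
$$\int_{B_{r_x}(x)}|DV|^q\le Cr_x^n .$$
By the Vitali covering lemma, $U$ is covered by countably many of these balls for which the balls $B_{r_x/5}(x)\subset B_1$ are disjoint. Summing gives $\int_U|DV|^q\le C$.

The field $V$ is continuous. Hence, for $\eta>0$, the field $(1-\eta/|V|)_+V$ belongs to $W^{1,q}(B_{1/2})$, and its gradient is bounded by $C|DV|\mathbf 1_U$. These fields converge uniformly to $V$ as $\eta\to0$, which proves the theorem. \qed

\begin{remark}
Let $u$ be $p$-harmonic with $p\ge p_0$, and let $s>0$. By Theorem \ref{th1}, (F4) applies locally in balls of radius $c|Du(x)|^{1/\alpha}$. Thus, away from the critical set,
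$$\big|D^j(|Du|^{s-1}Du)\big|\le C|Du|^{s-j/\alpha}.$$
Also $|Du|\le C\dist(\cdot,\{Du=0\})^\alpha$ near that set. It follows that $|Du|^{s-1}Du\in C^j$ for every integer $j<s\alpha$. In particular, $|Du|^{(p-2)/2}Du$ is $C^1$ in all dimensions once $p$ exceeds an absolute constant. This property was conjectured in \cite{BDW}, and was obtained in \cite{Oh1} above a threshold depending on $n$.
\end{remark}

\appendix

\section{Proof of Lemma \ref{algebra}}\label{appA}

Put
$$a=1-e_1\cdot e_2=\tfrac12|e_1-e_2|^2,\qquad d_1=\frac{f_1\cdot e_2}a,\qquad d_2=\frac{f_2\cdot e_1}a,\qquad q_i=\ell_i-d_i .$$
We have $|\xi_i+t\dot\xi_i|=\rho_i(1+t\ell_i+t^2|f_i|^2/2)+O(t^3)$. So the derivative of $\log Q$ in the direction $\dot\xi_i$ is $q_i$, and
$$\frac{D^2Q(\dot\xi,\dot\xi)}{\rho_1\rho_2}=|f_1-f_2|^2+2a(\ell_1\ell_2-\ell_1d_2-\ell_2d_1)=|f_1-f_2|^2+2a(q_1q_2-d_1d_2).$$
Since $Q=a\rho_1\rho_2$, it follows that
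$$D^2\log Q(\dot\xi,\dot\xi)=P-q_1^2-q_2^2,\qquad P=\frac{|f_1-f_2|^2}a-2d_1d_2 .$$
Now $(f_1-f_2)\cdot(e_1-e_2)=-a(d_1+d_2)$. Hence $|f_1-f_2|^2\ge a(d_1+d_2)^2/2$, and
\begin{equation}\label{Ppos}
P\ge\tfrac12(d_1-d_2)^2 .
\end{equation}

Let $\pi_0=\rho_0^2/N$, and let $\pi_i=\rho_i^2/(100N)$ for $i=1,2$. Then $\pi_0\ge1/2$ and $\pi_1,\pi_2\le1/25$. The numbers $\psi_i=\Psi_{\xi_i}\cdot\dot\xi_i$ are given by $\psi_0=2\pi_0\ell_0$ and $\psi_i=q_i+2\pi_i\ell_i$ for $i=1,2$. In particular,
\begin{equation}\label{qi}
q_i^2\le2\psi_i^2+8\pi_i^2\ell_i^2 .
\end{equation}
Put $\Pi=\sum_{i=0}^2\pi_i(\ell_i^2+|f_i|^2)$. Then
$$D^2\log N(\dot\xi,\dot\xi)=2\Pi-4\Big(\sum_{i=0}^2\pi_i\ell_i\Big)^2\ge2\Pi-3\psi_0^2-12\sum_{i=1}^2\pi_i^2\ell_i^2 .$$
We add the two Hessians and use $20\pi_i\le1$ for $i=1,2$. This gives
$$D^2\Psi(\dot\xi,\dot\xi)+4\sum_{i=0}^2\psi_i^2\ge P+\Pi+\sum_{i=0}^2\psi_i^2=:\mathcal D .$$

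It remains to bound the right-hand side in the lemma by $C\mathcal D$. By symmetry we may assume that $\rho_1\ge\rho_0/10$, so that $\pi_1\ge c$. Then $\ell_0^2$, $|f_0|^2$, $\ell_1^2$ and $|f_1|^2$ are at most $C\mathcal D$. By \eqref{qi}, so are $q_1^2$ and $q_2^2$. The same bound then follows in turn for $d_1^2=(\ell_1-q_1)^2$, for $d_2^2$ by \eqref{Ppos}, and for $\ell_2^2=(q_2+d_2)^2$. Finally,
$$\frac{|f_1-f_2|^2}a=P+2d_1d_2\le C\mathcal D .$$
Since $a\le2$, this also bounds $|f_2|^2$. \qed

\section{Proof of Lemma \ref{lyap}}\label{appB}

For a small absolute constant $\theta\in(0,1/10)$, let
$$F=F_1+\theta F_2,\qquad F_1=(|y|^2+\theta^8w^2)^{1/4},\qquad F_2=(|y|^2+w^2)^{1/4}.$$
The bounds on $F$, $DF$ and $D^2F$ hold with constants depending only on $\theta$. Let $\chi$ be smooth away from the origin and homogeneous of degree zero, with $0\le\chi\le1$. We require that $\chi=0$ for $|y|\le|w|/4$ and $\chi=1$ for $|y|\ge|w|/2$. Put $k=\chi\,y/|y|$. With $r=|y|$, we have $D_y^2F(k,k)=\chi^2\partial_r^2F$. By homogeneity, we may assume that $|Y|=1$.

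We use the identity
$$\partial_a^2(a^2+b^2)^{1/4}=\tfrac14(2b^2-a^2)(a^2+b^2)^{-7/4}.$$
It gives $\partial_w^2F_1\le\frac12\theta^8(r^2+\theta^8w^2)^{-3/4}\le\theta^2/2$ everywhere. For $r\le|w|/2$ it gives $\partial_w^2F_2\le-1/10$. Hence
$$\partial_w^2F\le-\theta/20\qquad\text{if }r\le|w|/2 .$$
On the set where $r\ge|w|/4$, the sum $\partial_r^2F+\partial_w^2F$ converges uniformly to $-\frac14r^{-3/2}\le-\frac14$ as $\theta\to0$. We fix $\theta$ so that
$$\partial_r^2F+\partial_w^2F\le-1/8\qquad\text{if }r\ge|w|/4 .$$
Finally,
$$\chi^2\partial_r^2F+\partial_w^2F=(1-\chi^2)\,\partial_w^2F+\chi^2(\partial_r^2F+\partial_w^2F)\le-\theta/20 ,$$
which proves the lemma. \qed

\end{document}
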